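\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cor*}{Corollary}
\newtheorem{Th}{Theorem}[section]
\newtheorem{lemma}[Th]{Lemma}
\newtheorem{cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem*{Def*}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hd}{\operatorname{hd}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bH}{\bar H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[A Soul Theorem for collapsing manifolds]{A Soul Theorem and a Connectedness Lemma for collapsing manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
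Let a sequence of Riemannian manifolds converge with a lower bound on sectional curvature. We show that the small balls over any point of the limit are Poincar\'e complexes, however singular the point and however strong the collapse. This confirms, in the Poincar\'e category, an expectation of Kapovitch from 2001. The same holds over convex sets cut out by concave functions. For dual sets in positive curvature we deduce both formulations of Wilking's Connectedness Lemma in homology. This restricts the topology of manifolds with $\sec\ge1$ and diameter almost $\pi/2$, with no assumption on the volume.
\end{abstract}
\maketitle

\section{Introduction}
Much of the interest in Alexandrov spaces comes from their role as limits of Riemannian manifolds. The question behind this paper is: \textit{What does a convex subset of the limit say about the topology of the manifolds?}

Inside a single manifold there are two classical answers. By the Soul Theorem \cite{CG72}, a compact convex domain in nonnegative curvature is a disk bundle over a closed totally geodesic submanifold. In positive curvature, such a submanifold carries much of the ambient topology:

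\begin{theorem*}[Connectedness Lemma \cite{Wil03}]
If $N^{n-k}$ is a closed totally geodesic submanifold of a closed positively curved manifold $M^n$, then the pair $(M,N)$ is $(n-2k+1)$-connected. Dually, $H_j(M\setminus N)=0$ for $j\ge 2k-1$.
\end{theorem*}

Nienhaus and Wulle \cite{NW26} recently showed that neither formulation survives in Alexandrov spaces, even for totally convex $N$. We therefore change two things. We consider convex sets that are cut out by concave functions, and we measure their homology in the approximating manifolds. The main task is then to recover Poincar\'e duality, on which the applications of both classical theorems depend.

This is already a problem when the convex set is a single point $x$ of the limit $X$. If $X$ is smooth, the balls over $x$ are homotopy equivalent to a closed manifold, the fiber of Yamaguchi's fibration \cite{Yam91}. Perelman \cite{Per97} obtained a homotopy version of the fibration theorem for limits without proper extremal subsets. Singular fibers were classified in dimensions three and four \cite{SY00,Yam4}, and their Euler characteristics were studied in \cite{Fuj22}. For arbitrary limits, Kapovitch proved:

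\begin{theorem*}[{\cite[Theorem 6.1]{Kap05}}]
If $n$-manifolds $(M_i,x_i)$ with $\sec\ge-1$ converge to $(X,x)$, then for small $r$ and large $i$ the ball $\bar B(x_i,r)$ is a manifold built from handles of index at most $n-\dim X$.
\end{theorem*}

He suspected that these balls always have the homotopy type of closed manifolds \cite[Remark 6.6]{Kap05}, as the Soul Theorem would suggest. Recall that a connected finite complex $P$ is a \textit{Poincar\'e complex} of dimension $b$ if there are a local system $\Z^w$ with fiber $\Z$ and a class in $H_b(P;\Z^w)$ whose cap product gives isomorphisms $H^j(P;L)\cong H_{b-j}(P;L\otimes\Z^w)$ for all local systems $L$. We use the same term for spaces homotopy equivalent to $P$. Our main result is:

\begin{thmA}
Let complete Riemannian $n$-manifolds $(M_i,x_i)$ with $\sec\ge-1$ converge to an Alexandrov space $(X,x)$ with $\dim X\ge1$. For every sufficiently small $r>0$ and all large $i$, the ball $D_i=\bar B(x_i,r)$ is a Poincar\'e complex, of some dimension $n-k_i$ with $k_i\ge\dim X$. The homotopy fiber of $\partial D_i\hookrightarrow D_i$ has the integral homology of $S^{k_i-1}$, and is homotopy equivalent to it if $\dim X\ge3$.
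\end{thmA}

So each ball behaves like a disk bundle over a soul. For example, a closed manifold that collapses to an interval is the union of two such pieces.

Now let $A$ be a limit of manifolds with $\sec\ge1$. If $\diam A>\pi/2$, the manifolds are eventually spheres \cite{GS77}, so suppose $\diam A=\pi/2$. Following \cite{GG87}, a nonempty set $N\subset A$ is a \textit{dual set} if it consists of all points at distance $\pi/2$ from some nonempty subset. Dual sets are totally convex. The examples of \cite{NW26} are not of this kind, since their diameter is less than $\pi/2$.

\begin{thmB}
Let closed $n$-manifolds $M_i$ with $n\ge2$ and $\sec\ge1$ converge to a space $A$ of diameter $\pi/2$, and let compact sets $N_i\subset M_i$ converge to a dual set $N$. Let $D_i$ be the closed $\pi/4$-neighborhood of $N_i$, and $D_i'$ the closure of its complement. For large $i$, these are Poincar\'e complexes whose dimensions $n-k$ and $n-k'$ satisfy $k+k'\ge n+1$. In particular, for all coefficients,
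\[
H_j(M_i,D_i)=0\ \text{ for } j\le n-k,\qquad H_j(M_i\setminus D_i)=0\ \text{ for } j\ge k.
\]
\end{thmB}

Gromoll and Grove \cite{GG87} showed that a simply connected manifold with $\sec\ge1$ and diameter $\pi/2$ has the cohomology ring of a rank one symmetric space. Theorem B shows that part of their picture persists below $\pi/2$:

\begin{cor*}
For every $n\ge2$ there is $\eps>0$ such that any closed $M^n$ with $\sec\ge1$ and $\diam M>\pi/2-\eps$ is the union of two compact domains with common boundary, which are Poincar\'e complexes whose dimensions add up to at most $n-1$. Either $M$ is homeomorphic to a sphere, or there is $e\in H^k(M;\Z_2)$ with $0<k<n$ such that $e\cup\colon H^j(M;\Z_2)\to H^{j+k}(M;\Z_2)$ is surjective for $0\le j<n-k$ and injective for $0<j\le n-k$.
\end{cor*}

Two questions remain open. We do not show that the Poincar\'e complexes in Theorem A are closed manifolds, nor that the manifolds in the corollary are covered by cohomology spheres or projective spaces.

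The proof combines the soul construction of Cheeger, Gromoll and Perelman \cite{CG72,Per91} with a rescaling argument modeled on \cite{SY00,Yam4}. In a collapsed limit, only some faces of a convex set correspond to boundary in the manifolds. We detect these faces by local homology and show that the distance from them is concave, adapting Perelman's argument (compare \cite{Wor12}). Concavity and duality are proved together, by considering a least singular counterexample.

Section \ref{prelim} sets up the homology of a collapse and the class of convex sets we use. Section \ref{sec:dual} proves duality for these sets, and Section \ref{sec:app} derives the results stated above.

\subsection*{AI disclosure}
The results and the text of this paper were produced by an AI system.

\section{Preliminaries}\label{prelim}
We refer to \cite{BGP92,AKP24,Pet07} for Alexandrov spaces and gradient flows. A map is \textit{short} if it is $1$-Lipschitz. In a cone with apex $o$ we write $|x|=|ox|$ and $\ip xy=|x||y|\cos\angle(x,y)$. For a unit vector $\xi$, the function $\ip\cdot\xi$ is a Busemann function, hence convex.

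\subsection{The homology of a collapse}
Fix $n$. A \textit{limit space} is a countable family of complete connected pointed $n$-manifolds $(M_i,p_i)$ with $\sec\ge-\eps_i$, together with a nonprincipal ultrafilter along which $\eps_i\to0$. We denote it by its limit $(X,p)$, a nonnegatively curved Alexandrov space, but the manifolds are part of the data. Limits, the words ``almost all'' and the symbol $\prod$ refer to the ultrafilter; so $\prod$ is an ultraproduct.

The ultralimit of a sequence of limit spaces $X_j$ is a limit space, indexed by pairs $(j,i)$. In particular, tangent cones $T_xX=\lim(jX,x)$ are limit spaces.

For compact $A\subset X$ let $A_i^\eps\subset M_i$ be the set of points at distance less than $\eps$ from $A$, in metrics on $X\sqcup M_i$ realizing the convergence. A \textit{coefficient system near $A$} is a family $L=(L_i)$ of local systems of abelian groups on $A_i^\eps$, for some $\eps>0$. For compact pairs put
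\[
H_*(A,A';L)=\varprojlim_{\eps\to0}\prod H_*(A_i^\eps,{A'}_i^\eps;L_i),\qquad
H^*(A,A';L)=\varinjlim_{\eps\to0}\prod H^*(A_i^\eps,{A'}_i^\eps;L_i).
\]
\textit{For subsets of limit spaces, homology and cohomology always mean these groups.} A statement without coefficients refers to all coefficient systems.

Ultraproducts are \textit{countably saturated}: a countable system of equations and inequations, with maps given componentwise, is solvable if its finite subsystems are. Hence the towers above have no $\varprojlim^1$. Both theories therefore have exact sequences, excision and Mayer--Vietoris sequences for compact sets. They have cap products and vanish outside the degrees $0,\dots,n$.

By the isotopy lemma for distance functions \cite{GS77},
\begin{equation}\label{eq:stalk}
H_*(x;L)=\prod H_*(B(x_i,r);L_i)\qquad\text{for $x_i\to x$ and small $r$,}
\end{equation}
and likewise in cohomology. Let $\hd(x)$ be the top degree of $H_*(x;\Z_2)$, which is also that of $H^*(x;\Z_2)$.

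Two remarks will be used throughout. First, let $(A,A')\subset(E,D)$. We say that $A$ can be \textit{pushed into $D$} if for each $\eps$ there is $\delta$ such that almost all inclusions $(A_i^\delta,{A'}_i^\delta)\to(E_i^\eps,D_i^\eps)$ are homotopic, as maps of pairs, to maps into $D_i^\eps$. In that case $H_*(A,A')\to H_*(E,D)$ is zero.

Second, homology and cohomology are interchangeable in statements about all coefficients. By saturation, a map that vanishes on one of the limits above already vanishes between suitable terms. If it vanishes on cohomology with coefficients $\operatorname{Hom}(L_i,\mathbb Q/\Z)$, it vanishes on homology with coefficients $L_i$. Conversely, for complexes of dimension at most $m$, a composition of $m+1$ maps that vanish on homology with group ring coefficients is chain null-homotopic, so it vanishes on all cohomology.

Let $K\subset X$ be closed. We write $B_r(y)$ and $\bar B_r(y)$ for open and closed balls in $K$. For bounded open $U\subset K$ and compact $A\subset K$ put
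\[
\bH_*(U)=H_*(\bar U,\bar U\setminus U),\qquad H_*(K|A)=\varinjlim_{U\supset A}\bH_*(U).
\]
The next lemma is the usual local-to-global step in proofs of Poincar\'e duality. It applies to $A\mapsto H^j(A)$ and to $A\mapsto H_{-j}(K|A)$.

\begin{lemma}\label{lem:local}
Let $T^*$ and $T'^*$ be contravariant functors on the compact subsets of a compact metric space. Suppose that they have Mayer--Vietoris sequences, turn decreasing intersections into direct limits, and vanish below some fixed degree. A natural transformation that is compatible with these sequences and bijective on points is bijective.
\end{lemma}
\begin{proof}
Assume this in degrees less than $j$. A class in the kernel in degree $j$ vanishes on the members of a finite closed cover. If it vanishes on $A_1$ and $A_2$, a diagram chase shows that it vanishes on $A_1\cup A_2$. This gives injectivity. Similarly, each class in $T'^j$ is locally in the image. Preimages over $A_1$ and $A_2$ agree on $A_1\cap A_2$ by injectivity, and the same diagram yields a preimage over the union.
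\end{proof}

\begin{Def*}
A point $y\in K$ is \textit{trivial} if $H_*(K|y;L)=0$ for all $L$ near $y$. The set of trivial points is denoted by $Z(K)$. A class $\mu\in H_\kappa(K|A;\Z^w)$ \textit{gives duality at} $y\in A$ if
\[
\cap\,\mu\colon H^j(y;L)\to H_{\kappa-j}(K|y;L\otimes\Z^w)
\]
is bijective for all $j$ and all $L$ near $y$. It is a \textit{fundamental class along $A$} if it gives duality at every point of $A$.
\end{Def*}

By Lemma \ref{lem:local}, a fundamental class induces isomorphisms $H^j(A)\cong H_{\kappa-j}(K|A)$. Note that the systems $\Z^w$ near $A$ are classified by $w\in H^1(A;\Z_2)$.

Trivial points play the role of boundary points. If cigar-shaped surfaces collapse to a ray $X$, the end point of $K=X$ is not trivial, while the end point of a proper subray is.

\subsection{Admissible sets}
A nonempty closed set $K\subset X$ is \textit{convex} if any two of its points are joined by some shortest path in $K$. It is then a nonnegatively curved Alexandrov space.

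\begin{Def*}
A convex set $K$ is \textit{admissible} if there are constants $d_0\in(0,\infty]$ and $\Lambda\ge0$ with the following property. For all $R,\eps>0$ and almost all $i$, the inclusion of $V_i=\{x\in B(p_i,R)\mid d(x,K)<d_0\}$ into $M_i$ is the start of a homotopy $h_t$ with
\[
d(h_1x,K)\le\eps,\qquad d(h_tx,h_ty)\le\bigl(1+\Lambda d(x,K)+\Lambda d(y,K)\bigr)\,|xy|+\eps.
\]
Here $x\in V_i$, $y\in V_i\cup(K\cap B(p,R))$ and $|xy|<d_0$, and we put $h_ty=y$ for $y\in K$. The set is \textit{strongly admissible} if one can take $d_0=\infty$ and $\Lambda=0$.

An \textit{admissible cone} is a pair $(C,Q)$, where the limit space $C$ is a cone whose apex $o$ is the base point, and $Q$ is a strongly admissible subcone.
\end{Def*}

Limits of admissible cones are admissible cones. So are the tangent cones $(T_yX,T_yK)$ of an admissible set.

Call a function \textit{liftable} if it is locally a uniform limit of uniformly Lipschitz, uniformly semiconcave functions on the $M_i$. The distance from a closed set is liftable off that set, and so is its minimum with a constant.

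\begin{lemma}\label{lem:flow}
Let $K$ be admissible and $f$ liftable. On compact sets and for bounded time, the gradient flow of $f|_K$ in the Alexandrov space $K$ is approximated arbitrarily well by homotopies in almost all $M_i$. So it can be used for pushing.
\end{lemma}
\begin{proof}
A gradient curve $\alpha$ of a $\lambda$-concave function $f$ satisfies
\begin{equation}\label{eq:evi}
\tfrac{d}{dt}|\alpha q|^2\le 2f(\alpha)-2f(q)+\lambda|\alpha q|^2
\end{equation}
for nearby points $q$. In $M_i$, alternate $h_1$ with the flow of the approximating function for a short time $\tau$, choosing $\eps\ll\tau^2$.

Let $\alpha$ be a gradient curve in $K$. Let $x\in M_i$ be $\eps$-close to $\bar x\in K$, at a small distance $D$ from $\alpha(t)$. Apply \eqref{eq:evi} in $M_i$ with $q$ close to $\alpha(t+\tau)$, and in $K$ with $q=\bar x$. In the sum, the values of $f$ cancel up to $O(\tau)$. So the flow takes $x$ to a point whose squared distance from $\alpha(t+\tau)$ is at most $(1+O(\tau))D^2+O(\tau^2)$. This point is $O(\tau)$-close to $K$, so the same bound holds after applying $h_t$. After $O(1/\tau)$ steps we have $D^2=O(\tau)$.
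\end{proof}

\begin{lemma}\label{lem:polar}
Given any set of unit speed rays $\gamma$ from $p$, put $b_\gamma=\lim_{t\to\infty}(t-\dist_{\gamma(t)})$. Then $K=\{x\mid b_\gamma(x)\le0\text{ for all }\gamma\}$ is strongly admissible.
\end{lemma}
\begin{proof}
The function $-\max\{0,\sup b_\gamma\}$ is concave and liftable, and $K$ is its maximum set. Its flow is short and fixes $K$. By \eqref{eq:evi} it converges, uniformly on bounded sets, to a retraction onto $K$. Apply Lemma \ref{lem:flow} to the admissible set $X$.
\end{proof}

A radius $\rho$ is \textit{conical} at $y\in K$ if the directions of shortest paths from $y$ to the sphere $S\subset K$ of radius $\rho$ form a $\frac1{10}$-net in $\Sigma_yK$. All small radii are conical. At the apex of a cone, all radii are.

\begin{lemma}\label{lem:conical}
Let $K$ be admissible and $y\in K$. The groups $\bH_*(B_r(y))$ are constant on any compact interval of noncritical values of $\dist_y|_K$. If $\rho$ is conical at $y$ and $r\le\rho/10$, then
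\[
\bH_*(B_r(y))\cong H_*(K|y),\qquad H_*(y)\cong H_*(\bar B_r(y)),\qquad H^*(\bar B_r(y))\cong H^*(y).
\]
Every coefficient system near $y$ extends to a neighborhood of $\bar B_{\rho/20}(y)$ whose size depends only on $\rho$, $d_0$ and $\Lambda$.
\end{lemma}
\begin{proof}
The flow of $\min\{\dist_y,r\}$ pushes a noncritical annulus into its outer sphere. This gives the first claim.

Let $0<|xy|\le\rho/10$. By hinge comparison at $y$, every point $s\in S$ nearest to $x$ has $\tilde\angle yxs>3\pi/4$. Hence $x$ is not critical for $\dist_y$, and the flow of $\dist_S$ decreases $\dist_y$ at a definite rate. So this flow contracts $\bar B_r(y)$ to $y$. Coefficient systems are extended by pulling back along $h_1$ and the lifted contraction.
\end{proof}

For an admissible cone $(C,Q)$ write $Q=\R^l\times Q'$, where $Q'$ contains no line. We call $\R^l$ the \textit{axis} and put $c(Q)=\dim Q'$. Let $B'$ and $\Sigma'$ be the closed unit ball and the unit sphere of $Q'$. Put
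\[
Q^\perp=\{x\in C\mid \ip xy\le0\text{ for all }y\in Q\},\qquad \hat Q=Q^{\perp\perp}\supset Q.
\]
By Lemma \ref{lem:polar}, $\hat Q$ is strongly admissible.

\begin{lemma}\label{lem:cone}\mbox{}
\begin{enumerate}
\item $H_*(B')\cong H_*(o)$ and $H_j(Q|\Sigma')\cong H_{j-l-1}(\Sigma')$. For $y$ on the axis, $H_j(Q|y)\cong H_{j-l}(B',\Sigma')$.
\item The map $H_*(Q|o)\to H_*(\hat Q|o)$ is bijective.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Translations along the axis and the radial motions of $Q'$, in both directions, are gradient flows of distance functions. So in a product with an interval in one of these directions, the inclusion of each slice is a homology isomorphism. The formulas follow from exact sequences of triples, one interval at a time.

(2) If $Q=\{o\}$ then $\hat Q=Q$. Otherwise let $u(x)$ be the maximum of $\ip x\zeta$ over unit vectors $\zeta\in Q$. Since $\hat Q\cap Q^\perp=\{o\}$, we have $u>0$ on $\hat Q\setminus\{o\}$. Let $E$ be the closed unit ball of $C$ and $D=E\cap\{u\ge\theta\}$, with $\theta>0$ small.

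Up to arbitrarily small errors, the homotopies $h_t$ for $Q$ and for $\hat Q$ do not increase distances to points of $Q$. Hence they preserve $E$ and $D$, and
\[
H_*(Q\cap E,Q\cap D)\cong H_*(E,D)\cong H_*(\hat Q\cap E,\hat Q\cap D).
\]
The radial flow identifies the outer groups with the two local homology groups.
\end{proof}

\subsection{Convergence}
Let $X=\lim X_j$, and let convex sets $K_j\subset X_j$ converge to $K$. For compact $A\subset K$, let $N_j^\eps$ be its closed $\eps$-neighborhood in $X_j$. The convergence is \textit{faithful} if for all $A$ and $\eps$ there is $\delta$ such that, for almost all $j$,
\[
H_*(N_j^\delta,N_j^\delta\cap K_j)\to H_*(N_j^\eps,N_j^\eps\cap K_j)
\]
is zero. This holds if the $K_j$ are admissible with common constants $d_0$ and $\Lambda$.

The towers $\prod_jH_*(N_j^\eps)$ are interleaved with those defining $H_*(A)$. If the convergence is faithful, we may therefore compute with $N_j^\eps\cap K_j$, also for pairs and in cohomology. For $y_j\to y$ this gives
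\begin{equation}\label{eq:faithful}
\begin{gathered}
H_*(y)=\varprojlim_{r\to0}\prod H_*(\bar B_r(y_j)),\qquad H^*(y)=\varinjlim_{r\to0}\prod H^*(\bar B_r(y_j)),\\
\bH_*(B_r(y))=\varprojlim_{s\uparrow r}\prod\bH_*(B_s(y_j)).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:limit}
Let $K_j\to K$ faithfully and $y_j\to y$.
\begin{enumerate}
\item If almost all $K_j$ have a fundamental class along $\bar B_\rho(y_j)$, then $K$ has one along $\bar B_{\rho/2}(y)$.
\item Let $K$ and the $K_j$ be admissible with common constants, and let $\rho$ be conical at $y$ and at almost all $y_j$. Then $\hd(y)=\lim\hd(y_j)$, and $y$ is trivial if and only if almost all $y_j$ are. A class gives duality at $y$ if and only if its components do so at almost all $y_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The classes $w_j$ define $w\in H^1(\bar B_{3\rho/4}(y);\Z_2)$, and the fundamental classes then define $\mu\in\bH_*(B_{3\rho/4}(y);\Z^w)$. Let $x_j\to x\in\bar B_{\rho/2}(y)$. By \eqref{eq:faithful}, the cap product with $\mu$ at $x$ is the direct limit, as $r\to0$, of the maps
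\[
\prod H^*(\bar B_r(x_j))\to\prod H_*(K_j|\bar B_r(x_j)).
\]
These are bijective by Lemma \ref{lem:local}.

(2) By Lemma \ref{lem:conical} and \eqref{eq:faithful}, the groups $H_*(y)$, $H^*(y)$ and $H_*(K|y)$ are the ultraproducts of the corresponding groups at $y_j$. Any choice of coefficient systems near the $y_j$ defines one near $y$. An ultraproduct of maps is bijective if and only if almost all of them are.
\end{proof}

Part (2) applies to a point of an admissible set and the apex of its tangent cone. It also applies at \textit{regular} points of $K$, that is, where $T_yK$ is Euclidean. These points are dense, and shortest paths between them consist of regular points \cite{BGP92,Pet98}. If $y$ is regular and $\dim K_j=\dim K$, then strainers show that some $\rho$ is conical at all points of $K$ near $y$, and at all points of $K_j$ near $y_j$. Applying Lemma \ref{lem:conical} to nested balls with nearby centers, we obtain the following facts for admissible sets.

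\begin{itemize}
\item[(R1)] The function $\hd$ takes a constant value $\hd_0(K)$ on the regular points. This value is preserved under convergence as in (2) without loss of dimension.
\item[(R2)] A class defined on a connected open subset of $K$ gives duality at all of its regular points or at none.
\item[(R3)] At a regular point, the top degree of $H_*(K|y;\Z_2)$ is $\dim K+\hd_0(K)$. This follows from Lemma \ref{lem:cone}(1) for the tangent cone.
\end{itemize}

\section{Duality}\label{sec:dual}
Call an admissible cone $(C,Q)$ \textit{tame} if one of the following holds:
\begin{itemize}
\item[(a)] some class in $H_*(Q|\bar B_1(o);\Z^w)$ gives duality at $o$ and at the regular points of $B_1(o)$;
\item[(b)] the apex is trivial, and $\hd(o)\le\hd_0(Q)+\max\{c(Q)-2,0\}$.
\end{itemize}
The inequality in (b) will force trivial points to occur in codimension one. The goal of this section is:

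\begin{Th}\label{thm:tame}
Every admissible cone is tame.
\end{Th}

\begin{lemma}\label{lem:tame}\mbox{}
\begin{enumerate}
\item A tame cone satisfies $\hd(o)\le\hd_0(Q)+\max\{c(Q)-1,0\}$.
\item If admissible cones $(C_j,Q_j)$ converge to a tame cone $(C,Q)$ and $\dim Q_j=\dim Q$, then almost all of them are tame.
\item If $C$ is isometric to $\R^n$, then $(C,Q)$ is tame.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume (a) and $c(Q)\ge1$. By (R3), the class has degree $\kappa=l+c(Q)+\hd_0(Q)$. By Lemma \ref{lem:cone}, $H^j(o;\Z_2)\cong H_{\kappa-j-l}(B',\Sigma';\Z_2)$, and this group vanishes if $\kappa-j-l\le0$.

(2) Use Lemma \ref{lem:limit}(2) at the apex and at one regular point, together with (R1), (R2) and $c(Q)\le\lim c(Q_j)$.

(3) Distance coordinates embed larger and larger balls of $M_i$ as open subsets of $\R^n$, and converge to the identity \cite{BGP92}. So our groups are the ordinary ones, with coefficients in an ultraproduct, and $\hd=0$. Linear subspaces satisfy (a), and all other convex cones satisfy (b).
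\end{proof}

\subsection{The trivial set}
\begin{Prop}\label{prop:concave}
Let $K$ be an admissible set all of whose iterated tangent cones are tame. Then $Z=Z(K)$ is a proper closed subset, and $K$ has a fundamental class along every compact subset of $K\setminus Z$. If $Z\ne\emptyset$, then $\dist_Z$ is concave on $K$.
\end{Prop}
\begin{proof}
The hypothesis is inherited by tangent cones, so each step applies to them as well.

\textit{Step 1: Fundamental classes.} Regular points are not trivial, by (R3). If $z\notin Z$, its tangent cone satisfies (a). By Lemma \ref{lem:limit}(2) and (R2), there is a class $\mu_z$ on a small ball $U$ about $z$ that gives duality at $z$ and at the regular points of $U$. Its degree is $\kappa=\dim K+\hd_0(K)$. Its reduction mod $2$ is nonzero on a dense subset of $U$, hence at every point of $U$. So $Z$ is closed, and triviality can be tested with coefficients $\Z_2$.

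Near $y\in U$ we have $\mu_z=u\cap\mu_y$ for some $u\in H^0(y;\Z^{w_z}\otimes\Z^{w_y})$. Both classes give duality at regular points close to $y$, so $u$ is an isomorphism of coefficient systems. Thus $\mu_z$ gives duality at every point of $U$. In the same way, fundamental classes along $A_1$ and $A_2$ differ along $A_1\cap A_2$ by an isomorphism of their coefficient systems. Glue the systems by this isomorphism, and the classes by the Mayer--Vietoris sequence.

\textit{Step 2: Half-spaces.} Let $Q$ be an iterated tangent cone of $K$, and let $\xi\in Q$ be a unit vector such that
\begin{equation}\label{eq:half}
o\in Z(Q)\subset\{\ip\cdot\xi\le0\}.
\end{equation}
We claim that $\ip\cdot\xi\ge0$ on $Q$.

Suppose $\ip\eta\xi<0$ for a unit vector $\eta\in Q$, and let $\xi'\in Q$ be a unit vector farthest from $\eta$. Hinge comparison at $\xi'$ in the unit sphere gives $\ip\xi\eta\ge\ip{\xi'}\eta\ip\xi{\xi'}$. Hence $\ip\xi{\xi'}>0$, and $\xi'$ is not trivial.

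If $x\ne\xi'$ were critical for $\dist_{\xi'}$ on $Q$, then $|\xi'y|^2\le|\xi'x|^2+|xy|^2$ for all $y\in Q$. Scaling $y$ to infinity gives $\ip xy\le\ip{\xi'}y$. For $y=\eta$ this implies $|x|\ge1$, and for $y=x$ it then implies $x=\xi'$. So there are no critical points, and $\bH_*(B_3(\xi'))\to H_*(Q|\xi')$ is bijective. But this map factors through $\bH_*(B_2(o))=0$. Thus $\xi'$ is trivial, a contradiction.

\textit{Step 3: $Z$ is extremal.} For $z\in Z$ let $T_zZ=\lim(jZ,z)$. Step 1 and Lemma \ref{lem:limit} give
\begin{equation}\label{eq:tangent}
o\in Z(T_zK)\subset T_zZ.
\end{equation}
Let $q\in K\setminus Z$, and suppose $\dist_q|_Z$ has a local minimum at $z$. Then a direction $\xi$ from $z$ to $q$ satisfies \eqref{eq:half}. By Step 2, $z$ is critical for $\dist_q$ on $K$. This says that $Z$ is extremal in $K$, so gradient flows of distance functions preserve it \cite[Section 4.1]{Pet07}.

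The flow of $\frac12\dist_z^2$ for time $\log j$ is $j$-Lipschitz. It takes the point at fraction $1/j$ of a shortest path $[zy]$ to $y$. Letting $j\to\infty$, we get
\begin{equation}\label{eq:log}
d(y,Z)\le d(\log_zy,T_zZ)\le d(\log_zy,Z(T_zK))\qquad\text{for all }y\in K.
\end{equation}

\textit{Step 4: Distance to the trivial set of a cone.} We claim that \eqref{eq:half} implies
\begin{equation}\label{eq:barrier}
d(y,Z(Q))\le\ip y\xi\qquad\text{for all }y\in Q.
\end{equation}
By Step 2, $\xi$ is perpendicular to the axis and to $Z(Q)$. In particular $c(Q)\ge1$. We use induction on $c(Q)$.

Suppose first that $Z(Q)$ lies in the axis. The fundamental class along $\Sigma'$ is nonzero mod $2$. Since $o$ is trivial, Lemma \ref{lem:cone}(1) gives
\[
0\ne H_\kappa(Q|\Sigma';\Z_2)\cong H_{\kappa-l-1}(\Sigma';\Z_2)\cong H_{\kappa-l-1}(o;\Z_2).
\]
So $\hd(o)\ge\hd_0(Q)+c(Q)-1$, and (b) forces $c(Q)=1$. Then $Q$ is a half-space with inner normal $\xi$. Its whole boundary is trivial by Lemma \ref{lem:cone}(1), and \eqref{eq:barrier} holds.

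Otherwise choose $\zeta\in Z(Q)$ off the axis, so that $c(T_\zeta Q)<c(Q)$. The vectors $\zeta$ and $\xi$ span a flat quadrant. Let $\nu\in T_\zeta Q$ be the direction in it parallel to $\xi$. The convex function $b=\ip\cdot\xi$ vanishes on $Z(Q)$, and $d_\zeta b\ge\ip\cdot\nu$. By \eqref{eq:tangent}, the pair $(T_\zeta Q,\nu)$ satisfies \eqref{eq:half}. Now \eqref{eq:log} and induction give
\[
d(y,Z(Q))\le\ip{\log_\zeta y}\nu\le d_\zeta b(\log_\zeta y)\le b(y).
\]

\textit{Step 5: Concavity.} Let $x\in K\setminus Z$, let $z\in Z$ be a nearest point, and let $\xi$ be a direction from $z$ to $x$. By \eqref{eq:log}, \eqref{eq:barrier} and angle comparison,
\[
d(y,Z)\le\ip{\log_zy}\xi\le\frac{|zy|^2+|zx|^2-|xy|^2}{2|zx|}\qquad\text{for all }y\in K,
\]
with equality at $y=x$. The right side is concave along any shortest path through $x$. So along a shortest path, $\dist_Z$ has a global affine upper support function wherever it is positive. Being continuous and nonnegative, it is either identically zero or positive in the interior. In both cases it is concave.
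\end{proof}

\subsection{Moving away from the trivial set}
Let $K$ be as in Proposition \ref{prop:concave}, with $Z\ne\emptyset$. Let $a>0$ be such that $K^a=\{x\in K\mid d(x,Z)\ge a\}$ is nonempty. The flow of the concave function $\min\{\dist_Z,a\}$ is short and fixes $K^a$. It converges to a short retraction $\Pi\colon K\to K^a$, and the trajectory of $x$ stays within $2d(x,K^a)$ of $x$. By Lemma \ref{lem:flow}, this flow can be used for pushing on $K\setminus Z$.

\begin{lemma}\label{lem:erode}\mbox{}
\begin{enumerate}
\item $K^a$ is admissible, and $d(x,K^a)=o(|px|)$ as $x\to\infty$ in $K$. If $a=\max\dist_Z$, then $\dim K^a<\dim K$.
\item Let $A,E\subset K$ be compact, with $E$ containing a neighborhood of each ball $\bar B_{2d(x,K^a)}(x)$, $x\in A$. Then $H_*(A,A\cap K^a)\to H_*(E,E\cap K^a)$ is zero.
\item Let $A^+$ be a compact neighborhood of a compact set $A$ in $K$. Every class in $H_*(A;\Z_2)$ is homologous, in a compact subset of $K$, to a class on $\Pi(A^+)$.
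\end{enumerate}
\end{lemma}
\begin{proof}
(1) On a small neighborhood of $K^a$, the homotopy $h_t$ for $K$ ends near $K^{a/2}$. Following it by the lifted flow shows that $K^a$ is admissible.

Fix $q\in K^a$ and let $x_m\to\infty$ in $K$. A subsequence of the directions of $[qx_m]$ converges to the direction of a ray $\gamma$, and $d(x_m,\gamma)=o(|qx_m|)$ by hinge comparison. Along $\gamma$ the function $\dist_Z$ is concave and nonnegative, hence nondecreasing. So $\gamma\subset K^a$. Finally, the maximum set is convex and has empty interior in $K$.

(2) and (3). We first move classes off $Z$. Let $W\subset K$ be a small open neighborhood of $A$. For compact $Y\subset Z\cap\bar W$ put
\[
T_*(Y)=\varinjlim_{A_1}H_*(A_1|Y\cap A_1),
\]
where $A_1$ runs through the compact subsets of $W$. For a point $y\in W$ this is $H_*(K|y)=0$, and for $y\notin W$ it is zero as well. By Lemma \ref{lem:local}, $T_*(Z\cap\bar W)=0$.

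Hence a given class on $A$, or on $(A,A\cap K^a)$, vanishes in $H_*(A_1,A_1\setminus U)$ for some $A_1\supset A$ and some neighborhood $U$ of $Z\cap\bar W$ disjoint from $K^a$. So it comes from the compact set $A_1\setminus U\subset W\setminus Z$. Now push this set along the flow.
\end{proof}

Starting from $K$, we replace the current set by the maximum set of its function $\dist_Z$, as long as $Z\ne\emptyset$ and the maximum is attained. Provided all tangent cones that occur are tame, this stops after at most $n$ steps. We call the resulting admissible set $S$ the \textit{reduction} of $K$. Either $Z(S)=\emptyset$, or the nonempty sets $S^a$ leave every compact set as $a\uparrow\sup\dist_{Z(S)}$.

\subsection{Rescaling}
In the next lemma, $C$ is identified with the limit of the constant sequence $(C)_j$, so that all spaces involved are indexed by pairs $(j,i)$.

\begin{lemma}\label{lem:rescale}
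Let the limit space $C=\lim(M_i,o_i)$ be a cone that is not isometric to $\R^n$. There are points $p_{ji}\in M_i$ and scales $\delta_{ji}$, with $\lim_ip_{ji}=o$ and $\lim_i\delta_{ji}=0$, such that the spaces $(X_j,p_j)=\lim_i(\delta_{ji}^{-1}M_i,p_{ji})$ have the following properties.
\begin{enumerate}
\item No tangent cone of $X_j$ is isometric to $C$. There are rays $\gamma_x$ from $p_j$ of speed $|x|$, for $x\in C$, with $d(\gamma_x(t),\gamma_y(t'))\ge d(tx,t'y)$.
\item For any $\rho_j\ge1$, the map $x\mapsto\lim\gamma_x(\rho_j)$ is an isometry from $C$ onto $Y=\lim\rho_j^{-1}X_j$. Its inverse is a limit of gradient flows of $\frac12\dist^2_{p_{ji}}$. These induce isomorphisms between the homology and cohomology groups of all corresponding compact pairs.
\item Almost all inclusions $B(p_{ji},\delta_{ji}/2)\subset B(p_{ji},3)$ are homotopy equivalences.
\end{enumerate}
\end{lemma}
\begin{proof}
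(1) Let $\eta_j\to0$ be less than half the pointed Gromov--Hausdorff distance between the unit balls of $C$ and $\R^n$. Fix $j$. Call $(p,r)$ \textit{good} if $r^{-1}\bar B(p,r)\subset r^{-1}M_i$ is at distance less than $\eta_j$ from the unit ball of $C$. Choose $r_i\to0$ so slowly that $(o_i,r_i)$ is good.

Starting there, replace $(p,r)$ by a good pair $(p',r')$ with $r'\le r/2$ and $|pp'|\le r/\sqrt{r_i}$, as long as one exists. The centers stay within $2\sqrt{r_i}$ of $o_i$. The process stops, because very small balls there are almost Euclidean. Let $(p_{ji},\delta_{ji})$ be the last pair. A tangent cone of $X_j$ isometric to $C$ would allow one more step.

For $x\in C$ choose $x_i\to x$ and shortest paths $g_x\colon[0,1]\to M_i$ from $p_{ji}$ to $x_i$. They converge to the rays $\gamma_x$, and the inequality is Toponogov's theorem.

(2) Consider any scales $s=s_{ji}\in[\delta_{ji},1]$, and let $Y_s=\lim(s^{-1}M_i,p_{ji})$. The map $x\mapsto\lim g_x(s)$ from $C$ to $Y_s$ is noncontracting. Shortest paths likewise give a noncontracting map from the unit ball of $Y_s$ to that of $\lim X_j$, which is isometric to the unit ball of $C$. A noncontracting self-map of a compact metric space is a surjective isometry. So the unit balls of $C$ and $Y_s$ are isometric. The same holds for balls of any radius $R>1$: use the scales $Rs$ if $Rs\le1$, and the self-similarity of $C$ otherwise. Hence $x\mapsto\lim g_x(s)$ is an isometry onto $Y_s$.

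Let $\sigma$ be the flow of $\frac12\dist^2_{p_{ji}}$ for time $\log(1/s)$. It takes $g_x(s)$ to $x_i$. At distance $r$ from $p_{ji}$, this function is $(1+\eps_ir^2)$-concave. Therefore $\sigma\colon s^{-1}M_i\to M_i$ is $(1+o(1))$-Lipschitz on bounded sets, and converges to the inverse isometry.

Fix $x\in C$, and let $\rho$ be so small that $\dist_x$ has no critical points in the punctured ball of radius $20\rho$. For almost all $(j,i)$ and \textit{all} $t\in[\delta_{ji},1]$, the distance from $g_x(t)$ has no critical values in $[\rho t/10,10\rho t]$. Otherwise we could choose a bad $t$ for each index and obtain a critical point in $Y_t\cong C$.

Divide $[s,1]$ at points $t_m$ with ratios $t_{m+1}/t_m$ close to $1$. By the Lipschitz estimate there are radii $r_m\in[\rho,2\rho]$ such that the flow maps $B_m=B(g_x(t_m),r_mt_m)$ into $B_{m+1}$. Inside $B(g_x(t_m),5\rho t_m)$, this map is homotopic to the inclusion. Both $B_m$ and $B_{m+1}$ include into that ball by homotopy equivalences. So each step is a homotopy equivalence, and so is
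\[
\sigma\colon B(g_x(s),\rho s)\to B(x_i,2\rho).
\]
Thus $\sigma$ induces isomorphisms on the cohomology of points. Lemma \ref{lem:local} extends this to compact sets, and pairs and homology follow. Now take $s=\rho_j\delta_{ji}$.

(3) By the same argument, $\dist_{p_{ji}}$ has no critical values in $[\delta_{ji}/2,3]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:tame}}
For cones write $T\le T'$ if there is a noncontracting map between their closed unit balls that preserves the distance from the apex. This is a closed partial order on the compact space of isometry classes of nonnegatively curved cones of dimension at most $n$. By Toponogov's theorem, every tangent cone of a nonnegatively curved space is at least as large as its asymptotic cone.

Suppose that some admissible cone is not tame. Choose one, $(C_0,Q_0)$, with $\dim Q_0$ maximal. Consider all admissible cones $(C,Q)$ that are not tame and have $Q\ge Q_0$. By Lemma \ref{lem:tame}(2), their pairs of isometry classes form a compact set. Choose $(C,Q)$ maximal in this set. Then:
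\begin{itemize}
\item[($*$)] An admissible cone $(C_1,Q_1)$ with $C_1\ge C$ and $Q_1\ge Q$ is tame, unless $C_1\cong C$ and $Q_1\cong Q$.
\end{itemize}
We show that $(C,Q)$ is tame after all. By Lemma \ref{lem:tame}(2), we may replace it by the limit of the constant sequence. By Lemma \ref{lem:tame}(3), Lemma \ref{lem:rescale} applies to $C$. Put
\[
K_j=\{x\in X_j\mid b_{\gamma_\xi}(x)\le0\text{ for all unit vectors }\xi\in Q^\perp\}.
\]
This set is strongly admissible. It contains the rays $\gamma_\zeta$ for $\zeta\in\hat Q$, and its points have distance at least $t$ from each $\gamma_\xi(t)$. Hence $\rho_j^{-1}K_j\to\hat Q$ faithfully, for any $\rho_j\ge1$.

Every iterated tangent cone of $X_j$ is strictly larger than $C$. The asymptotic cone of $K_j$ is at least $Q$, and by Lemma \ref{lem:erode}(1) it does not change during reduction. So ($*$) applies at each step, and $K_j$ has a reduction $S_j$.

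Let $S_j'$ be either $S_j$ or a nonempty set $S_j^{a_j}$. If $\rho_j$ grows fast enough, then each step from $K_j$ to $S_j'$ moves the points within distance $j\rho_j$ of $p_j$ by at most $\rho_j/j$. Lemma \ref{lem:erode}(2) and the exact sequences of triples then show:
\begin{equation}\label{eq:reduce}
\rho_j^{-1}S_j'\to\hat Q\ \text{ faithfully, for all sufficiently fast growing $\rho_j$.}
\end{equation}

\textit{Case 1: $Z(S_j)=\emptyset$ for almost all $j$.} By Proposition \ref{prop:concave}, $S_j$ has a fundamental class along each ball. By \eqref{eq:reduce}, Lemma \ref{lem:limit}(1) and Lemma \ref{lem:rescale}(2), the cone $\hat Q\subset C$ has a fundamental class along its unit ball. By Lemma \ref{lem:cone}(2), this class comes from $Q$, so it vanishes at the points of $\hat Q\setminus Q$. Hence $Q=\hat Q$, and (a) holds.

\textit{Case 2: For almost all $j$, the sets $S_j^a$ leave every compact set.} We verify (b).

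We first show that the apex is trivial. Since $K_j$ has nonnegative curvature, the critical values of $\dist_{p_j}|_{K_j}$ are less than some $R_j$. Choose $a_j$ so that $S_j'=S_j^{a_j}$ misses $\bar B(p_j,R_j)$, and then $\rho_j>R_j$ as in \eqref{eq:reduce}. By \eqref{eq:faithful}, a class in $H_*(\hat Q|o)\cong\bH_*(B_2(o))$ is represented by classes in $\bH_*(S_j'\cap B(p_j,\rho_j))$. Their images in
\[
\bH_*(K_j\cap B(p_j,\rho_j))\cong\bH_*(K_j\cap B(p_j,R_j))
\]
are zero. So $H_*(\hat Q|o)=0$ in $Y$, and hence in $C$. By Lemma \ref{lem:cone}(2), the apex of $Q$ is trivial.

It remains to bound $\hd(o)$. Choose nonzero classes $\alpha\in H_{\hd(o)}(B(p_{ji},3);\Z_2)$. By Lemma \ref{lem:rescale}(3) and strong admissibility, they come from classes on $K_j\cap\bar B(p_j,1)$. Apply Lemma \ref{lem:erode}(3) at each step of the reduction, and once more for $S_j^a$ with $a$ close to its supremum. Using small neighborhoods $A^+$, this moves the classes to compact sets $F_j\subset K_j$ of diameter at most $3$, at distances $\rho_j\to\infty$ from $p_j$. For these new scales, $\rho_j^{-1}F_j$ converges to a unit vector $v\in\hat Q$. By Lemma \ref{lem:rescale}(2), $\alpha$ comes from $H_*(v;\Z_2)$ in $C$.

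Let $\zeta$ be a unit vector on the axis of $Q$. Then $\gamma_\zeta$ and $\gamma_{-\zeta}$ form a line, along which $K_j$ splits. A nonnegative concave function is constant on lines. So all sets in the reduction split as well, and all retractions $\Pi$ preserve the coordinate along the line. This coordinate is therefore at most $3$ in absolute value on $F_j$, which gives $\ip v\zeta=0$.

Now apply the homotopies $h_t$ for $Q$, with $R\to\infty$ and $\eps\to0$. Since they are almost short, we obtain a point $v'\in Q$ such that $\alpha$ is carried by arbitrarily small balls about $v'$. Thus $\hd(o)\le\hd(v')$. Moreover $|v'\zeta|\le|v\zeta|$ for all $\zeta\in Q$, and hence $\ip{v'}\zeta\ge\ip v\zeta$. So $v'$ is perpendicular to the axis, and $v'\ne o$ because $v\notin Q^\perp$.

It follows that $c(T_{v'}Q)\le c(Q)-1$. In particular $T_{v'}Q\not\cong Q$, and $(T_{v'}C,T_{v'}Q)$ is tame by ($*$). Lemma \ref{lem:tame}(1) and (R1) give
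\[
\hd(o)\le\hd(v')\le\hd_0(Q)+\max\{c(Q)-2,0\}.
\]
So (b) holds. In both cases $(C,Q)$ is tame, a contradiction. \qed

\begin{cor}\label{cor:duality}
Let $K$ be a compact admissible subset of a limit space. There is a class $\mu\in H_b(K;\Z^w)$ such that
\[
\cap\,\mu\colon H^j(K;L)\to H_{b-j}(K;L\otimes\Z^w)
\]
is bijective for all $j$ and all coefficient systems $L$ near $K$.
\end{cor}
\begin{proof}
By Theorem \ref{thm:tame}, $K$ has a reduction $S$, and $Z(S)=\emptyset$ by compactness. So $S$ has a fundamental class in $H_*(S|S)=H_*(S)$. Lemma \ref{lem:erode}(2), applied to the whole set at each step, shows that $S\subset K$ induces isomorphisms in homology, and hence in cohomology. In particular, $\Z^w$ extends to $K$.
\end{proof}

\section{Applications}\label{sec:app}
\subsection{The Soul Theorem}
The following argument is due to Spivak \cite{Spi67}.

\begin{lemma}\label{lem:spivak}
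Let $D$ be a compact $n$-manifold with nonempty boundary which is a Poincar\'e complex of dimension $n-k$. Then $(D,\partial D)$ has a Thom class $\tau$ of degree $k$, with twisted integer coefficients. The homotopy fiber $F$ of $\partial D\hookrightarrow D$ has the integral homology of $S^{k-1}$, and $\tau$ restricts to a generator of $H^k(CF,F)$.
\end{lemma}
\begin{proof}
Define $\tau$ by $\tau\cap[D,\partial D]=\mu$. The two dualities show that cap and cup products with $\tau$ are isomorphisms for all local coefficients. Pass to the universal cover of $D$. Cap product with $\tau$ maps the Serre spectral sequence with fiber $(CF,F)$ to the one with fiber a point, lowering degrees by $k$. It is bijective on total homology and the base is simply connected. By the comparison theorem, it is bijective on the homology of the fibers.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $r$ be so small that Kapovitch's theorem applies and $\dist_x$ has no critical points in $\bar B(x,r)\setminus\{x\}$. Suppose that infinitely many $D_i$ are not Poincar\'e complexes, and choose an ultrafilter concentrated on them.

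The manifolds $(jM_i,x_i)$ make $C=T_xX$ a limit space. The set $\{o\}=C^\perp$ is admissible by Lemma \ref{lem:polar}. For fixed $j$ and large $i$, the inclusion $B(x_i,r/j)\subset D_i$ is a homotopy equivalence. So by \eqref{eq:stalk} the groups of $o$ are ultraproducts of those of the $D_i$. Corollary \ref{cor:duality} provides classes on the $D_i$. If almost all of them failed to give duality, choosing a bad local system for each index would contradict that corollary. This proves the first claim.

Lemma \ref{lem:spivak} gives the homology of the fiber. By Kapovitch's handle decomposition, $k_i\ge\dim X$ and $(D_i,\partial D_i)$ is $(\dim X-1)$-connected. So for $\dim X\ge3$ the fiber is simply connected, and hence a homotopy sphere.
\end{proof}

\subsection{The Connectedness Lemma}
\begin{proof}[Proof of Theorem B]
Let $N'$ be the set of points at distance $\pi/2$ from $N$. Then $N$ is in turn the set of points at distance $\pi/2$ from $N'$.

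We first show that $N$ is admissible; the same argument applies to $N'$. On the cone $C(A)$, the function $-\max_{\xi\in N'}\ip\cdot\xi$ is concave, with maximum set $C(N)$. Its flow is short, converges to a retraction onto $C(N)$, and is a limit of gradient flows on the cones $C(M_i)$ \cite[Section 2.2]{Pet07}. A point of $A$ at distance $s<1/10$ from $N$ moves by at most $2s$. Projecting radially to $M_i$ therefore gives homotopies as required, with $d_0=1/10$ and a universal $\Lambda$.

At a point outside $N\cup N'$, any two nearest points of $N$ and $N'$ subtend a spherical comparison angle greater than $\pi/2$. So for each $\theta>0$ and large $i$, the function $\dist_{N_i}$ has no critical values in $[\theta,\pi/2-\theta]$. Hence the groups of $N$ and $N'$ are the ultraproducts of those of $D_i$ and $D_i'$. As in the previous proof, Corollary \ref{cor:duality} shows that these are Poincar\'e complexes for large $i$.

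It remains to show $k+k'\ge n+1$. Fix a large $i$, drop it from the notation, and use coefficients $\Z_2$. Put
\[
U=\{\dist_{N_i}<\pi/20\},\qquad U'=\{\dist_{N_i}>9\pi/20\}.
\]
These sets are at least $2\pi/5$ apart. Lemma \ref{lem:spivak} gives Thom classes $\tau\in H^k(M,M\setminus U)$ and $\tau'\in H^{k'}(M,M\setminus U')$. It also gives a finite $(k'-1)$-complex $P$, carrying a reduced cycle $[P]$, and a map $(CP,P)\to(M,M\setminus U')$ on which $\tau'$ evaluates to $1$. After a homotopy, $P$ maps into $U$ and the cone point maps to a fixed point $m\notin U\cup U'$. In the same way we get a $(k-1)$-complex $P'$ and a map $(CP',P')\to(M,U')$, with cone point $m$, on which $\tau$ evaluates to $1$.

Joining the cone lines gives a family of paths $\gamma$ from $U$ to $U'$, parametrized by $P\times P'$, with $\gamma(\frac12)=m$. Let $\Delta=\{0\le s\le t\le1\}$ and define
\[
\Phi\colon P\times P'\times\Delta\to M\times M,\qquad\Phi(\gamma,s,t)=(\gamma(s),\gamma(t)).
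\]
Over $\partial\Delta$ this map avoids $U'\times U$. So the number
\[
I=\langle\Phi^*(\tau'\times\tau),[P]\times[P']\times[\Delta]\rangle
\]
is defined, and it is invariant under homotopies of the family with fixed end points.

The map $\Phi$ also avoids $U'\times U$ over the lines $s=\frac12$ and $t=\frac12$. These cut $\Delta$ into a square and two triangles. The square contributes $1$ to $I$. Over each triangle, $\Phi$ is independent of one of the factors $P$, $P'$, so the triangles contribute $0$. Hence $I=1$.

Suppose that $k+k'\le n$, so that $\dim(P\times P')\le n-2$. Geodesics longer than $\pi$ have index at least $n-1$. By Morse theory \cite{Mil63}, applied over the skeleta of a fine subdivision, the family can be deformed with fixed end points until all paths are shorter than $11\pi/10$. But a path that visits $U$, $U'$, $U$, $U'$ in this order has length at least $6\pi/5$. So the new $\Phi$ avoids $U'\times U$ altogether, and $I=0$. This is a contradiction.

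Thus $D'$ is a Poincar\'e complex of dimension at most $k-1$, which is the dual formulation. By the Thom isomorphism, $H_j(M,D)\cong H_j(D',\partial D')$ vanishes for $j<k'$, and in particular for $j\le n-k$.
\end{proof}

\begin{proof}[Proof of the Corollary]
If $\diam M>\pi/2$, then $M$ is the union of two disks \cite{GS77}. A sequence of counterexamples to the first claim would therefore subconverge to a space of diameter $\pi/2$. Such a space contains a dual set, which contradicts Theorem B.

If both complexes have dimension $0$, they are contractible and their common boundary is a homology sphere. Then $M$ is a homotopy sphere, hence homeomorphic to a sphere. Otherwise we may assume $k<n$. Let $e\in H^k(M;\Z_2)$ be the image of $\tau$. As in \cite{Wil03}, multiplication by $e$ factors as
\[
H^j(M)\to H^j(D)\cong H^{j+k}(M,D')\to H^{j+k}(M).
\]
By Theorem B, the first map is injective for $j\le n-k$ and surjective for $j<n-k$. The last map is surjective for $j\ge0$ and injective for $j>0$.
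\end{proof}

\end{document}
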